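\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

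\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{criterion}{Monodromy Criterion}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{definitionintro}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A short proof of arithmetic finiteness]{A short proof of arithmetic finiteness for very irregular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the nondensity theorem of Kr\"amer and Maculan, and of the Shafarevich conjecture for very irregular varieties which they derive from it. Instead of semisimplifying Galois representations, we follow one irreducible subrepresentation through $p$-adic Hodge theory. The argument also removes their numerical conditions.
\end{abstract}

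\subjclass[2020]{11G35 (primary), 11F80, 14D07, 14K12 (secondary)}
\keywords{Shafarevich conjecture, irregular variety, good reduction, Galois representation, monodromy}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper gives a new proof of the main theorem of Kr\"amer and Maculan \cite[th.~D]{KM} on the nondensity of integral points, and of the finiteness theorems that they deduce from it. The proof of nondensity is contained in sections~\ref{sec:flat} and~\ref{sec:LV}. No result of \cite{KM} is used.

\subsection{The Shafarevich conjecture}
Fix a number field $K$ and a finite set of primes $\Sigma$. For a given class of varieties over $K$, the Shafarevich conjecture predicts that only finitely many of them have prescribed numerical invariants and good reduction outside $\Sigma$. Faltings \cite{Fal83} proved this for curves and abelian varieties. Lawrence and Venkatesh \cite{LV} later found a way to bound integral points by $p$-adic period maps, which Lawrence and Sawin \cite{LS} applied to hypersurfaces in abelian varieties. Kr\"amer and Maculan extended the method to the following class.

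\begin{definitionintro}
A smooth projective geometrically connected variety over $K$ is \emph{very irregular} if, over $\bar K$, its Albanese morphism is a closed embedding whose normal bundle is nonzero and ample.
\end{definitionintro}

\subsection{Intrinsic results}
Very irregular varieties are canonically polarized. A \emph{good model} of a canonically polarized variety is a smooth proper model over $\cO_{K,\Sigma}$ whose relative canonical bundle is ample. The variety has \emph{good reduction} if such a model exists.

\begin{theoremintro}\label{thm:A}
For each $c$, the very irregular surfaces over $K$ with good reduction and $c_2=c$ form finitely many isomorphism classes.
\end{theoremintro}

In arbitrary dimension we fix the Hilbert polynomial of the canonical bundle.

\begin{theoremintro}\label{thm:B}
For each $P\in\bbQ[z]$, the very irregular varieties over $K$ with good reduction and Hilbert polynomial $P$ form finitely many isomorphism classes.
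\end{theoremintro}

In \cite[th.~A, B]{KM} these statements are proved for $d$-dimensional varieties $X$ under three more hypotheses: the bound $h^0(X,\Omega^1_X)\ge 2d+2$, the exclusion of certain Euler characteristics, and the inequality
\begin{equation}\label{eq:KM}
(-1)^d\chi(X\times X,\Omega^d_{X\times X})\;\le\;\tfrac12\chi_{\mathrm{top}}(X\times X).
\end{equation}

\subsection{Extrinsic result}
Let $A$ be an abelian variety of dimension $g$ over $K$ with an ample line bundle $\cL$. We call $X\subset A$ a \emph{product} if it is geometrically isomorphic to a product of two varieties of positive dimension. It is \emph{isogenous to a product} if its quotient by its stabilizer in $A$ is a product.

\begin{theoremintro}\label{thm:C}
Let $g\ge3$ and let $P\in\bbQ[z]$ have degree $d<g$. The smooth geometrically connected subvarieties $X\subset A$ with ample normal bundle, good reduction and Hilbert polynomial $P$ for $\cL$ which are not isogenous to a product form finitely many orbits under translation by $A(K)$.
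\end{theoremintro}

This contains \cite[th.~C]{KM}, where $d<(g-1)/2$, the numerical conditions are imposed, and symmetric powers of curves are excluded.

\subsection{Independent monodromy}\label{sec:monodromy}
Here we work over $\bbC$. Let $\pi\colon\cX\to S$ be a smooth proper morphism with connected fibers of dimension $d$ over a smooth connected variety, and let $f\colon\cX\to A$ be a morphism to an abelian variety. A torsion character $\chi$ of $H_1(A,\bbZ)$ defines a rank one local system $\bbL_\chi$ on $A$. Put
\[ V_\chi\;=\;R^d\pi_*f^*\bbL_\chi. \]

\begin{definitionintro}
A tuple $(\chi_1,\dots,\chi_N)$ of torsion characters is \emph{independent} if
\begin{enumerate}
\item $R^j\pi_*f^*\bbL_{\chi_i}=0$ for all $i$ and all $j\neq d$;
\item the algebraic monodromy group of $V_{\chi_1}\oplus\dots\oplus V_{\chi_N}$ contains a product $G_1\times\dots\times G_N$, where $G_i\subset\GL(V_{\chi_i,s})$ is a nontrivial connected semisimple group acting irreducibly.
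\end{enumerate}
The family has \emph{independent monodromy} if for each $N$ all torsion $N$-tuples outside a finite union of torsion translates of linear subvarieties are independent. A \emph{linear subvariety} consists of the characters that come from a quotient of $A^N$ of smaller dimension.
\end{definitionintro}

The following input is needed only for theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}.

\begin{criterion}[\cite{JKLM}]
Let $g=\dim A\ge3$ and $0<d<g$. Suppose that the geometric generic fiber $X$ of $\pi$ is embedded by $f$ with ample normal bundle and trivial stabilizer. If $X$ is neither a product nor a translate of a subvariety defined over $\bbC$, then the family has independent monodromy.
\end{criterion}

Indeed, the derived connected Tannaka group $G^*$ of $X$ is simple by \cite[th.~A]{JKLM}. It acts irreducibly, in dimension $|\chi_{\mathrm{top}}(X)|\ge g$, by \cite[prop.~3.3]{JKLM}. Outside a finite union of translates as above, (1) holds by generic vanishing, and the monodromy contains $(G^*)^N$ by \cite[th.~4.10]{JKLM}, a result that goes back to Lawrence and Sawin.

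\subsection{Nondensity of integral points}
Now let $S$ be a smooth geometrically connected variety over $K$. Let $\cX\to S$ be smooth and proper with geometrically connected fibers of dimension $d$, and let $f\colon\cX\to A$ be a morphism to an abelian variety over $K$. Our main result is:

\begin{theoremintro}\label{thm:D}
Suppose that the family has independent monodromy for every embedding $K\hookrightarrow\bbC$. Then for every finite extension $K'$ of $K$ and every finite type model of $S_{K'}$ over a ring $\cO_{K',\Sigma'}$, the integral points of the model are not Zariski dense.
\end{theoremintro}

Let us check that this implies \cite[th.~D]{KM}. There the fibers satisfy \eqref{eq:KM}, and (2) is replaced by the condition that the monodromy group has a normal subgroup $\prod G_i$ with $G_i=\mathrm{SL}_e$, $\mathrm{Sp}_e$ or $\mathrm{SO}_e$, where $e$ is the rank of $V_{\chi_i}$. Inequality \eqref{eq:KM} rules out $e=1$. The torus $\mathrm{SO}_2$ does not occur, because the connected monodromy group is semisimple \cite[cor.~4.2.9]{Del71}. So (2) holds.\footnote{Properness is a standing assumption in \cite[sect.~10.1]{KM}. So is, tacitly, $e\neq0$: for the constant family $A\times\mathbb{A}^1\to\mathbb{A}^1$ one has $e=0$, the hypotheses are vacuous, and the integral points are dense.}

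The idea of the proof is as follows. An integral point $s$ gives a Galois representation $V_s$ on a twisted cohomology group of the fiber. By Faltings' finiteness lemma, a dense set of integral points would have a dense subset on which all $V_s$ contain the same irreducible representation $W$. Let $a$ be the smallest Hodge weight of $V_s$. Purity forces $W$ to have a Hodge weight $>a$ for at least half of the $p$-adic embeddings of the base field. For each such embedding, the inclusion $W\subset V_s$ produces a nonzero flat section of the Gauss--Manin connection whose value at $s$ lies in $F^{a+1}$. By irreducibility of the monodromy, this is a nontrivial condition. Along a Frobenius orbit of embeddings all these sections are determined by a single matrix of size at most $e\times e$. A long orbit therefore gives more conditions than there are parameters.

\subsection{Comparison with previous approaches}
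The proofs in \cite[sect.~10--11]{LV}, \cite{LS} and \cite{KM} fix the whole semisimplification of $V_s$ and estimate the dimension of the locus of compatible Hodge flags. In \cite[sect.~5--8]{KM} this takes buildings, $p$-adic Hodge theory and Faltings' lemma for disconnected reductive groups, and estimates on Bruhat cells. Those estimates are the origin of \eqref{eq:KM}, which persists in the sequel \cite{KM25} and was verified for complete intersections by Lu \cite{Lu}.

We fix only $W$, so our conditions are linear in the unknown inclusion and none of these tools is needed. A direct argument replaces the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}. Since any irreducible semisimple group will do, we also bypass the analysis of wedge powers, spin groups and exceptional groups in \cite{JKLM,KLM} and the moduli of symmetric powers in \cite[sect.~2]{KM}.

Much of the argument is borrowed. The overall strategy, the use of semilinearity of Frobenius, and the purity constraint on subrepresentations come from \cite{LV}; their treatment of nonsimple representations in the proof of the Mordell conjecture is the closest precedent. Twisting by characters with long Frobenius orbits comes from \cite{LS}. Section~\ref{sec:flat} adapts the differential approach to Ax--Schanuel theorems of Ax \cite{Ax} and of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[th.~A]{BCFN}. Section~\ref{sec:applications} follows the outline of \cite[sect.~4]{KM}. What appears to be new is to use one vector of a fixed subrepresentation in place of a Hodge flag, and to choose the $p$-adic place afterwards by averaging.

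\subsection*{Conventions}
`Dense' means Zariski dense. Weights refer to geometric Frobenius elements, and the Hodge filtration of $\bbQ_p(-1)$ jumps at $1$.

\section{Proof of theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}}\label{sec:applications}

In this section we take theorem~\ref{thm:D} for granted. We may enlarge $\Sigma$ whenever the added primes do not depend on the variety $X$ under consideration.

\subsection{Models}
We use three known facts.
\begin{itemize}
\item[(M1)] A morphism from the generic fiber of a smooth $\cO_{K,\Sigma}$-scheme to that of an abelian scheme extends to the models \cite[1.2, prop.~8]{BLR}.
\item[(M2)] An isomorphism between the generic fibers of good models extends to the models \cite[cor.~1]{MM}.
\item[(M3)] A canonically polarized variety over $\bar K$ has only finitely many forms over $K$ with good reduction \cite[lemma~4.1]{Jav}.
\end{itemize}

\subsection{Proof of theorem~\ref{thm:C}}
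The case $d=0$ is trivial, so let $d>0$. We may assume that $A$ extends to an abelian scheme $\cA$. The subvarieties $X$ in question lie in a family of finite type, so their intersection numbers are bounded.

\medskip
\emph{Step 1: Reduction to trivial stabilizer.} The stabilizer $G$ of $X$ is finite and acts freely, so its order divides $c_1(\omega_X)^d>0$. We may therefore fix $G$ and assume that it extends to a finite \'etale subgroup $\cG\subset\cA$. By (M2), $\cG$ acts on a good model of $X$. The action is free, because the morphism to $\cA$ given by (M1) is equivariant. The quotient is a good model of $X/G$. The subvarieties $X/G\subset A/G$ have ample normal bundle, trivial stabilizer and finitely many Hilbert polynomials, and they determine $X$. As $A(K)\to(A/G)(K)$ has finite cokernel, we may assume $G=0$.

\medskip
\emph{Step 2: Integral points.} Enlarge $\Sigma$ so that $\cO_{K,\Sigma}$ is principal and proposition~\ref{prop:bounded} applies to all remaining primes. Then a fixed power of the canonical bundle embeds each good model in a projective space $\bbP^M$, with finitely many possibilities for $M$. Fix $M$. By (M1) the good models become subschemes of $\bbP^M\times\cA$, with finitely many Hilbert polynomials. So they define a set $Z$ of integral points on a finite type open subscheme $\cH$ of the Hilbert scheme, over which the universal family is smooth with geometrically connected fibers.

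Let $T$ be an irreducible component of the closure of $Z$ in $\cH_K$. It is geometrically irreducible because its rational points are dense. By Noetherian induction it suffices to show that the points of $Z$ in some dense open subset of $T$ give a single $A(K)$-orbit of subvarieties.

\medskip
\emph{Step 3: Monodromy.} Let $S\to T$ be a projective resolution. After enlarging $\Sigma$, it spreads out to a proper morphism to $\cH$. A dense subset of $Z\cap T$ then lifts to integral points of $S$. By theorem~\ref{thm:D}, for some embedding $K\hookrightarrow\bbC$ the family over $S$ does not have independent monodromy.

The geometric generic fiber is embedded in $A$ with ample normal bundle, since these conditions are open. If it were a product or had nontrivial stabilizer, then by spreading out the same would hold for all fibers over a dense open subset, including fibers from $Z$. So by the Monodromy Criterion it is a translate of a constant subvariety. Spreading out again, the complex fibers over a dense open subset are translates of each other. Finally, if $X'=X+x$ with $X$ and $X'$ defined over $K$, then $x$ is unique because the stabilizer is trivial, and hence $x\in A(K)$. \qed

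\subsection{Proof of theorem~\ref{thm:B}}
If $\dim\Alb(X)\le2$, then $X$ is a curve of genus two and we conclude by \cite{Fal83}. So assume $\dim\Alb(X)\ge3$.

By Matsusaka's theorem \cite{Mat72}, the varieties $X$ are fibers of one smooth projective family over a $K$-variety. A polarization of its relative Albanese scheme induces polarizations of the $\Alb(X)$. Their degrees, and the resulting Hilbert polynomials of $X_{\bar K}\subset\Alb(X)_{\bar K}$, take finitely many values. Each $\Alb(X)$ has good reduction by the N\'eron--Ogg--Shafarevich criterion. By \cite{Fal83} we may thus assume that $\Alb(X)$ is a fixed polarized abelian variety $A$.

Over $K$, the variety $X$ embeds in a torsor under $A$. The class of this torsor is killed by the degree of any zero-cycle on $X$, hence by $n=c_1(\omega_X)^d$. By Hensel's lemma, the torsor has a point over an unramified extension of $K_v$ for each $v\notin\Sigma$. Its class therefore lifts to a class in $H^1(K,A[n])$ that is unramified outside $\Sigma$ and $n$. There are finitely many such classes, so one finite extension $K'$ splits all the torsors, and $X_{K'}\subset A_{K'}$.

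It remains to see that $Y=X/G$ is not a product, where $G$ is the stabilizer; theorem~\ref{thm:C} over $K'$ and (M3) then finish the proof. We work over $\bar K$. The morphism $\Alb(Y)\to A/G$ is surjective and $\dim\Alb(Y)\le\dim\Alb(X)$, so it is an isogeny. If $Y=Y_1\times Y_2$, the ample normal bundle of $Y$ is thus $N_1\boxplus N_2$, where $N_i$ is the normal bundle of $Y_i\to\Alb(Y_i)$. One summand is nonzero, say $N_1$. It is trivial on $\{y\}\times Y_2$, a contradiction. \qed

\subsection{Proof of theorem~\ref{thm:A}}
We have $0<c_1^2\le3c_2$ by the Bogomolov--Miyaoka--Yau inequality, and $c_1^2$ and $c_2$ determine the Hilbert polynomial. So theorem~\ref{thm:B} applies. \qed

\section{Flat sections and subbundles}\label{sec:flat}

In this section we prove the transcendence statement that concludes the proof of theorem~\ref{thm:D}. Let $E$ be a finite extension of $\bbQ_p$, embedded in $\bbC$ as an abstract field. Let $S$ be a smooth geometrically connected variety over $E$. Suppose we are given
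\begin{itemize}
\item vector bundles $\cV_1,\dots,\cV_n$ on $S$ with integrable connections, whose complex local systems satisfy condition (2) of section~\ref{sec:monodromy};
\item subbundles $\cF_i\subsetneq\cV_i$;
\item an affinoid domain $\Omega\subset S^{\mathrm{an}}$, isomorphic to a closed polydisc, on which each $\cV_i$ has a basis of flat sections;
\item a finite dimensional $E$-vector space $U$, with linear maps $c_i$ from $U$ to the space of flat sections of $\cV_i$ over $\Omega$.
\end{itemize}

\begin{proposition}\label{prop:flat}
Let $Z\subset\Omega(E)$ be dense in $S$. Suppose that for each $s\in Z$ there is $u_s\in U$ with
\[ 0\;\neq\;c_i(u_s)(s)\;\in\;\cF_{i,s}\qquad\text{for } i=1,\dots,n. \]
Then $n\le\dim S+\dim U$.
\end{proposition}

\begin{proof}
The compact set $\Omega(E)$ is covered by finitely many small polydiscs, so we may assume that $S$ is affine and the $\cV_i$ are trivial. Write the connection on $\bigoplus\cV_i$ as $\rd-\Theta$, and let $\Gamma$ be the group of invertible block diagonal matrices. The flat bases give an analytic map $\Phi\colon\Omega\to\Gamma$ with $\rd\Phi=\Theta\Phi$. We identify $c_i(u)$ with its coordinate vector in the flat basis. After scaling, all $u_s$ lie in a closed unit ball of $U$.

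\medskip
\emph{Step 1: The Zariski closure.} The Tate algebra $R$ of the product of $\Omega$ with this ball is Noetherian. Replacing $Z$ by a subset that is still dense in $S$, we may thus assume that the ideal $\frp\subset R$ of functions vanishing at all $(s,u_s)$ is prime. The regular locus of the affinoid domain $R/\frp$ is open and nonempty, so it contains one of these rational points. Expansion at that point embeds $R/\frp$ in a ring $E[[t_1,\dots,t_k]]$.

Let $T\subset S\times U\times\Gamma$ be the Zariski closure of the points $(s,u_s,\Phi(s))$, and write $(s,u,Y)$ for the coordinates. Substituting $Y=\Phi(s)$ gives
\[ E[T]\;\subset\;R/\frp\;\subset\;E[[t_1,\dots,t_k]]. \]
So $T$ is integral, and geometrically so because its rational points are dense. It dominates $S$. Replace $T$ by a smooth dense open subset on which
\begin{equation}\label{eq:incidence}
0\;\neq\;Y_i\,c_i(u)\;\in\;\cF_{i,s}\qquad\text{for } i=1,\dots,n,
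\end{equation}
and on which the algebraic $\Lie\Gamma$-valued one-form
\[ \alpha\;=\;Y^{-1}(\rd Y-\Theta Y) \]
has constant rank. For $x\in T(\bbC)$ let $\frh_x\subset\Lie\Gamma_\bbC$ be the image of the tangent space at $x$ under $\alpha$.

\medskip
\emph{Step 2: The subspace $\frh_x$ is constant.} Locally on $T(\bbC)$ write $Y=\Psi(s)\,\xi$, where $\Psi$ is a holomorphic $\Gamma$-valued solution of $\rd\Psi=\Theta\Psi$. Then $\alpha=\xi^{-1}\rd\xi$. By the constant rank theorem, $\xi$ is locally a submersion onto a submanifold of $\Gamma(\bbC)$. The space $\frh_x$ is the left translate to the identity of the tangent space of this submanifold at $\xi(x)$, so locally it depends only on $\xi(x)$.

Hence if $\psi\in E(T)$ is a ratio of Pl\"ucker coordinates of $\frh_x$, then $\rd\psi$ vanishes on $\ker\rd\xi=\ker\alpha$. So $\rd\psi$ is an $E(T)$-linear combination of the entries of $\alpha$. The derivations $\partial/\partial t_j$ kill these entries because $\rd\Phi=\Theta\Phi$. They therefore kill $\psi$, and $\psi\in E$. Thus $\frh_x=\frh$ does not depend on $x$.

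\medskip
\emph{Step 3: Monodromy.} The Maurer--Cartan equation $\rd\alpha+\alpha\wedge\alpha=0$ shows that $\frh$ is a Lie subalgebra. Let $H\subset\Gamma(\bbC)$ be the corresponding connected Lie subgroup. Fix $x_0=(s_0,u_0,Y_0)\in T(\bbC)$ and normalize $\Psi(s_0)=Y_0$, so that $\xi(x_0)=1$. Use the frame $Y_0$ to view the monodromy group, and hence $G=G_1\times\dots\times G_n$, inside $\Gamma(\bbC)$.

Since $\xi^{-1}\rd\xi$ takes values in $\frh$, every analytic continuation of $\xi$ stays in $H$. As $Y$ is single valued, $H$ contains the monodromy of every loop in $T(\bbC)$. These loops give a subgroup of finite index in $\pi_1(S(\bbC))$, because $T\to S$ is dominant. So the Zariski closure $\bar H$ of $H$ contains the connected group $G$. By Chevalley's theorem \cite[cor.~7.9]{Bor}, $\Lie\bar H$ and $\frh$ have the same derived algebra. As $G$ is semisimple,
\[ \Lie G\;=\;[\Lie G,\Lie G]\;\subset\;[\Lie\bar H,\Lie\bar H]\;\subset\;\frh. \]

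\emph{Step 4: Counting dimensions.} Near $x_0$ the map $\xi$ is a submersion to $H$. So on a neighborhood of $1\in G$ there is a holomorphic map $\gamma\mapsto x(\gamma)\in T(\bbC)$ with $x(1)=x_0$ and $\xi(x(\gamma))=\gamma$. The locus where $x(\gamma)$ lies over $(s_0,u_0)$ has codimension at most $\dim S+\dim U$ in $G$ at the identity. On this locus $Y=Y_0\gamma$, so by \eqref{eq:incidence} it is contained in
\[ \prod_{i=1}^n\;\{\gamma_i\in G_i\mid Y_{0,i}\,\gamma_i\,c_i(u_0)\in\cF_{i,s_0}\}. \]
Each factor is a proper closed subset of the connected group $G_i$, since $c_i(u_0)\neq0$ and $G_i$ acts irreducibly. So the product has codimension at least $n$.
\end{proof}

\section{The Lawrence--Venkatesh method: Proof of theorem~\ref{thm:D}}\label{sec:LV}

We now show that a dense set of integral points would contradict proposition~\ref{prop:flat}.

\subsection{Setup}
The hypothesis is stable under finite extensions, so take $K'=K$. Enlarging $\Sigma$ only adds integral points. We may thus assume that $\Sigma$ contains the primes above $2$ and that all data are defined over $\cO_{K,\Sigma}$, with $S$ smooth, $A$ an abelian scheme and $\cX\to S$ smooth and proper. Suppose that $Z=S(\cO_{K,\Sigma})$ is dense. We write $\dim S$ for the dimension of the generic fiber.

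Choose a prime $p$ that splits completely in $K$ and lies below no prime of $\Sigma$, and fix an isomorphism $\bar\bbQ_p\simeq\bbC$. Every embedding $\sigma\colon K\to\bbC$ then takes values in $\bbQ_p$. Let $\Fr$ be the Frobenius automorphism of the maximal unramified extension of $\bbQ_p$.

\subsection{Numerics}
For a geometric fiber $X$ in characteristic zero, put
\[ h_i=(-1)^{d-i}\chi(X,\Omega^i_X),\qquad e=\sum_i h_i,\qquad a=\min\{i\mid h_i\neq0\}. \]
Serre duality gives $h_i=h_{d-i}$.

\begin{lemma}\label{lem:hodge}
If a torsion character $\chi$ satisfies the vanishing condition \textup{(1)}, then the Hodge numbers of $V_\chi$ are the $h_i$. Moreover $e>0$ and $a<d/2$.
\end{lemma}

\begin{proof}
Let $\cL_\chi$ be the torsion line bundle on $X$ attached to $\chi$. Hodge theory on a finite \'etale cover, together with (1), gives $H^j(X,\Omega_X^i\otimes\cL_\chi)=0$ for $i+j\neq d$. So the $i$-th Hodge number is $(-1)^{d-i}\chi(X,\Omega^i_X\otimes\cL_\chi)$, which is $h_i$ by Riemann--Roch.

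Now take an independent character $\chi$. Then $V_\chi$ has infinite monodromy, so $e>0$. The Galois conjugates of $\chi$ also satisfy (1). The sum of the corresponding local systems underlies an integral variation of Hodge structures. It is polarizable, at least over a dense open subset by Chow's lemma. If $a=d/2$, this variation has type $(d/2,d/2)$, so its polarization is definite and its monodromy is finite, a contradiction.
\end{proof}

From now on we fix
\[ N\;=\;4(\dim S+e^2). \]

\subsection{Choice of the character}
For a power $r$ of $2$ let $L=K(A[r])$, and let $I$ be the set of embeddings $\tau\colon L\to\bar\bbQ_p$. As $p$ is unramified in $L$, we may put $\tau^{(m)}=\Fr^{-m}\circ\,\tau$. If $\tau$ extends $\sigma$, it identifies $A[r](L)$ with $H_1(A_\sigma,\bbZ)/r$. A character $\chi$ of $A[r](L)$ thus defines a character $\chi_\tau=\chi\circ\tau^{-1}$ of $H_1(A_\sigma,\bbZ)$.

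\begin{lemma}\label{lem:character}
There are $r$, $\chi$ and integers $m_1,\dots,m_N$ such that the tuple
\[ (\chi_{\tau^{(m_1)}},\dots,\chi_{\tau^{(m_N)}}) \]
is independent for more than three quarters of all $\tau\in I$.
\end{lemma}

\begin{proof}
The characters in a torsion translate of a linear subvariety all kill some nonzero homology class. So for each $\sigma$ there is a finite set $C_\sigma$ of nonzero elements of $H_1(A_\sigma,\bbZ)^N$ with the following property: every torsion tuple that is not independent satisfies $\prod_i\chi_i(\gamma_i)=1$ for some $(\gamma_i)\in C_\sigma$.

The automorphism $\Fr$ acts on the Tate module $T_\sigma=H_1(A_\sigma,\bbZ)\otimes\bbZ_2$. No positive power of it fixes a nonzero vector, since an abelian variety over a finite field has finitely many rational points. Hence for $(\gamma_i)\in C_\sigma$ the element
\[ \delta\;=\;\Fr^{m_1}\gamma_1+\dots+\Fr^{m_N}\gamma_N\;\in\;T_\sigma \]
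vanishes for at most $M^{N-1}$ of the tuples $(m_i)\in\{1,\dots,M\}^N$. Taking $M$ large, we find $(m_i)$ such that all these finitely many elements $\delta$, for all $\sigma$, are nonzero.

For $\tau$ extending $\sigma$ we have $\prod_i\chi_{\tau^{(m_i)}}(\gamma_i)=\chi_\tau(\delta)$. As $\chi$ varies, $\chi_\tau$ runs through all characters of $T_\sigma/r$. The proportion of those that kill $\delta$ is the inverse of the order of $\delta$ modulo $r$, which tends to zero as $r$ grows. So for large $r$ and every $\tau$, more than three quarters of all $\chi$ give an independent tuple. Counting the pairs $(\chi,\tau)$ finishes the proof.
\end{proof}

\subsection{\'Etale and de Rham cohomology}
Fix data as in lemma~\ref{lem:character}. Let $E\subset\bar\bbQ_p$ be a finite extension of $\bbQ_p$ containing the values of $\chi$ and all the fields $\tau(L)$. Let $\cY\to\cX$ be the pullback of $[r]\colon A\to A$. Then $\cY\to S$ is smooth and proper, and $A[r](L)$ acts on it over the ring of $\Sigma$-integers of $L$. For $s\in Z$ and $\tau\in I$ consider the $\chi$-eigenspaces
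\[ V_s=H^d_{\text{\'et}}(\cY_{s,\bar L},E)^\chi,\qquad \cV_\tau=\bigl(\cH^d_{\mathrm{dR}}(\cY_L/S_L)\otimes_{L,\tau}E\bigr)^\chi. \]
The first is a representation of $\Gal(\bar L/L)$. The second is a vector bundle on $S\otimes_{K,\sigma}E$, where $\sigma=\tau|_K$. It has a Hodge filtration $F^\bullet$ and a Gauss--Manin connection, whose complex local system is $V_{\chi_\tau}$. (We normalize $\bbL_\chi$ accordingly; the other convention replaces $\chi$ by $\chi^{-1}$.)

Condition (1) for $\chi_\tau$ means that $H^j_{\text{\'et}}(\cY_{s,\bar L},E)^\chi=0$ for $j\neq d$. So it does not depend on $\tau$, and by lemma~\ref{lem:character} it holds. By lemma~\ref{lem:hodge}, every $\cV_\tau$ has rank $e$, its filtration jumps only in $[a,d-a]$, and $F^{a+1}\cV_\tau\neq\cV_\tau$.

We use the three standard inputs of the method, for which see also \cite[sect.~2--3]{LV}.

\medskip
(F1) \emph{Finiteness.} The representations $H^d_{\text{\'et}}(\cY_{s,\bar L},\bbQ_p)$ have a fixed dimension and are unramified outside $\Sigma$ and $p$. They are pure of weight $d$, with integral characteristic polynomials of Frobenius \cite[cor.~3.3.9]{Del80}. By Faltings' lemma \cite[th.~3.1]{Del85} they have finitely many semisimplifications. So the irreducible subrepresentations of the $V_s$ fall into finitely many isomorphism classes.

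\medskip
(F2) \emph{Comparison.} Let $W$ be an $E$-linear representation of $\Gal(\bar L/L)$ that is crystalline at all places $w\mid p$. The module $D(W)=\bigoplus_{w\mid p}D_{\mathrm{cris},w}(W)$ is free over $L\otimes_\bbQ E$, so
\[ D(W)\;=\;\bigoplus_{\tau\in I}D_\tau(W). \]
Each $D_\tau(W)$ is a filtered $E$-vector space of dimension $\dim W$. The crystalline Frobenius gives $E$-linear isomorphisms $\varphi\colon D_\tau(W)\to D_{\tau^{(1)}}(W)$. A subrepresentation of $W$ is crystalline and gives a $\varphi$-stable submodule with the induced filtration. By \cite{Fal89}, $V_s$ is crystalline and $D_\tau(V_s)=\cV_{\tau,s}$ as filtered spaces.

\medskip
(F3) \emph{Parallel transport.} Fix $\sigma$ and $o\in Z$. Let $\Omega$ be the closed polydisc of radius $|p|$ around $\sigma(o)$. Its $\bbQ_p$-points are the $\bbZ_p$-points congruent to $\sigma(o)$ modulo $p$. For all $\tau$ extending $\sigma$, the bundle $\cV_\tau$ has a basis of flat sections on $\Omega$. If $s\in Z$ and $\sigma(s)\in\Omega$, the resulting isomorphisms $\cV_{\tau,s}\to\cV_{\tau,o}$ commute with $\varphi$. Indeed, they come from identifying both sides with the crystalline cohomology of the common special fiber \cite[sect.~2]{BO}, \cite[sect.~3]{Ogu}.

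\subsection{Hodge weights of a subrepresentation}
Choose an irreducible subrepresentation in each $V_s$. By (F1), after replacing $Z$ by a dense subset, there are a fixed representation $W\neq0$ and embeddings
\[ j_s\colon W\hookrightarrow V_s\qquad\text{for all } s\in Z. \]
Call $\tau\in I$ \emph{active} if $F^{a+1}D_\tau(W)\neq0$.

\begin{lemma}\label{lem:active}
At least half of all $\tau\in I$ are active.
\end{lemma}

\begin{proof}
The filtration on $D(W)$ has $b=[L:\bbQ]\dim W$ jumps, counted with multiplicity. Let $t$ be their sum. The induced representation $\Ind_L^\bbQ W$ has dimension $b$ and is pure of weight $d$. As $p$ is unramified in $L$, it is crystalline at $p$ with filtered space $D(W)$. So the Tate twist $(\det\Ind_L^\bbQ W)(t)$ is a crystalline character of Hodge weight zero, and hence is unramified at $p$. By the Kronecker--Weber theorem it factors through a finite product of groups $\bbZ_q^\times$ with $q\neq p$, so it has finite order. Its weight $bd-2t$ therefore vanishes, and the mean of the jumps is $d/2$.

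By (F2) all jumps lie in $[a,d-a]$, and they equal $a$ if $\tau$ is not active. If $x$ is the proportion of active $\tau$, we get $d/2\le a+x(d-2a)$. Since $a<d/2$, this gives $x\ge1/2$.
\end{proof}

\subsection{End of the proof}
Each map $\tau\mapsto\tau^{(m_i)}$ permutes $I$. By lemma~\ref{lem:active}, the number of indices $i\le N$ for which $\tau^{(m_i)}$ is active has mean at least $N/2$ as $\tau$ varies. By lemma~\ref{lem:character}, the $\tau$ whose tuple is not independent contribute less than $N/4$ to this mean. So there is a $\tau$ whose tuple is independent and for which the number $n$ of such indices satisfies
\[ n\;>\;N/4\;=\;\dim S+e^2. \]
Renumber so that $\tau_i=\tau^{(m_i)}$ is active for $i\le n$, and choose
\[ 0\;\neq\;w_i\;\in\;F^{a+1}D_{\tau_i}(W). \]
All the $\tau_i$ extend $\sigma=\tau|_K$. As $S(\mathbb{F}_p)$ is finite, we may shrink $Z$ once more so that $\sigma(Z)$ lies in the polydisc $\Omega$ around one point $o\in Z$. Put
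\[ U\;=\;\Hom_E(D_\tau(W),\cV_{\tau,o}),\qquad\text{so that}\quad\dim U\le e^2. \]
For $u\in U$ let $c_i(u)$ be the flat section of $\cV_{\tau_i}$ over $\Omega$ whose value at $o$ is
\[ \varphi^{m_i}\,u\,\varphi^{-m_i}(w_i). \]

For $s\in Z$ let $u_s\in U$ be the composite of $D_\tau(j_s)$ with the parallel transport $\cV_{\tau,s}\to\cV_{\tau,o}$. Both maps commute with $\varphi$, by (F2) and (F3). Hence
\[ c_i(u_s)(s)\;=\;D_{\tau_i}(j_s)(w_i). \]
This is a nonzero vector of $F^{a+1}\cV_{\tau_i,s}$, because $D_{\tau_i}(j_s)$ is injective and respects the filtrations. Proposition~\ref{prop:flat}, applied to $\cV_i=\cV_{\tau_i}$ and $\cF_i=F^{a+1}\cV_{\tau_i}$, now gives $n\le\dim S+e^2$. This contradiction proves theorem~\ref{thm:D}. \qed

\appendix

\section{Boundedness of good models}

In this appendix we justify the projective embeddings used for theorem~\ref{thm:C}. They play no role in theorem~\ref{thm:D}. In \cite[sect.~4.1]{KM} they are drawn from Matsusaka's big theorem over arbitrary fields. We know a reference in all dimensions only in characteristic zero, so we prove what we need, along the lines of \cite{Mat70}.

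\begin{proposition}\label{prop:bounded}
Fix $(A,\cL)$ over $K$ and $P\in\bbQ[z]$ of degree $d$. There are $m\ge2$ and $p_0$ with the following property. Let $X\subset A$ be a smooth geometrically connected canonically polarized subvariety with Hilbert polynomial $P$ for $\cL$. If $X_0$ is a geometric fiber of characteristic $\ge p_0$ of a good model of $X$, then $\omega_{X_0}^m$ is very ample and has no higher cohomology.
\end{proposition}

\begin{proof}
Replacing $\cL$ by a power and taking $p_0$ large, we may assume that $\cL$ extends to a very ample line bundle on an abelian scheme. By (M1) we get a morphism $f\colon X_0\to A_0$ to its fiber. Write $\omega=\omega_{X_0}$. The polynomials $\chi(X_0,\omega^i\otimes f^*\cL^j)$ can be computed on $X$, so they are finite in number and we may fix one. Let $p_0$ exceed $d$ and all primes ramified in $K$. Then $X_0$ lifts to the Witt vectors, so Kodaira vanishing holds on it \cite[cor.~2.8]{DI}:
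\[ H^q(X_0,\omega^i\otimes f^*\cL^j)=0\qquad\text{for } q>0,\ i\ge2,\ j\ge0. \]
In particular the plurigenera of $X_0$ for $i\ge2$ are given by a fixed polynomial of degree $d$.

Taking $j$ large shows $R^qf_*\omega^2=0$ for $q>0$. It follows that $f_*\omega^2\otimes\cL^d$ is $0$-regular, hence globally generated. Since $c_1(f^*\cL)^d>0$, the map $f$ is generically finite. So the ample line bundle $\omega^2\otimes f^*\cL^{d+1}$ maps $X_0$ birationally onto a variety of bounded degree. Projecting to hypersurfaces, we see that the $X_0$ are birational to geometric fibers of one projective family $Y\to T$, with $T$ of finite type over $\bbZ$.

By Noetherian induction we may assume that $T$ is integral and that these fibers lie over a dense set of points. It then suffices to treat those over some dense open subset. If $T$ lies over a single prime, we enlarge $p_0$. Otherwise we resolve the generic fiber and shrink $T$ so that $Y\to T$ is smooth. By semicontinuity and birational invariance, the generic fiber has the same plurigenera as the $X_0$ for $i\ge2$, so it is of general type. Its canonical ring is finitely generated \cite{BCHM}. After further blowups, on the generic fiber we thus have
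\[ mK_Y\;\sim\;\psi^*H+D \]
for some $m\ge2$, where $\psi$ is a birational morphism onto a normal variety, $H$ is very ample, and $D$ is effective and exceptional. These properties persist on the geometric fibers $Y_t$ over a dense open subset of $T$. There the section ring of $mK_{Y_t}$ is that of $H$. So if $X_0$ is birational to $Y_t$, then $(X_0,\omega^m)\simeq(\psi(Y_t),H)$, and $\omega^m$ is very ample. Finally we take a common multiple of the finitely many integers $m$ obtained in this way.
\end{proof}

\end{document}
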